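# The isomorphism problem for enveloping skew fields of solvable Lie algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** By a theorem of McConnell, the skew field of fractions of any prime factor of the enveloping algebra of a solvable Lie algebra is described, over its centre, by a vector space with an alternating form and a finitely generated group of linear functionals. We prove that, after an elementary normalization, the skew field determines these data. In particular, two members of the three-dimensional family $\mathfrak g_\alpha$ of Gelfand and Kirillov have isomorphic enveloping skew fields exactly when their parameters are $GL_2(\mathbb Z)$-equivalent. We also prove that a quantum torus over any field is determined by its skew field of fractions.

## 1. Introduction

### The problem

Gelfand and Kirillov [GK] began the classification of the skew fields $D(\mathfrak g)=\operatorname{Frac}U(\mathfrak g)$. For solvable *algebraic* $\mathfrak g$ over $\mathbb C$, these are Weyl fields, by Borho–Gabriel–Rentschler [BGR], Joseph [J] and McConnell [M1]. For general solvable $\mathfrak g$, other skew fields occur. They have the following form.

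Let $K$ be a field of characteristic $0$. A *triple* $(V,\omega,L)$ over $K$ consists of a finite-dimensional $K$-space $V$, an alternating form $\omega$ on $V$, and a finitely generated additive subgroup $L\subset V^*$. An isomorphism of triples is an isometry $V\to V'$ whose transpose maps $L'$ onto $L$.

The algebra $A(V,\omega,L)$ is generated by $V$ and the group algebra $K[L]=\bigoplus_{a\in L}Kx^a$, with relations
$$[v,w]=\omega(v,w),\qquad [v,x^a]=a(v)x^a .$$
It is a noetherian domain of Gelfand–Kirillov (GK) dimension $n=\dim V+\operatorname{rk}L$. Write $D(V,\omega,L)$ for its skew field of fractions, and put
$$V_0=\{v\in V: a(v)=0\text{ for all }a\in L\}.$$
The triple is *nondegenerate* if $V_0\cap\operatorname{rad}\omega=0$. In that case $A(V,\omega,L)$ is simple and $D(V,\omega,L)$ has centre $K$ [MR, Ch. 14].

**McConnell's structure theorem** ([M1, M2, M4]; [MR, Ch. 14]). *Let $\mathfrak g$ be a finite-dimensional solvable Lie algebra over an algebraically closed field $k$ of characteristic $0$, and let $\mathfrak p$ be a prime ideal of $U(\mathfrak g)$. The localization of $U(\mathfrak g)/\mathfrak p$ at its nonzero $\operatorname{ad}\mathfrak g$-eigenvectors is isomorphic to $A(V,\omega,L)$ for a nondegenerate triple over its centre $K$, which is a field.*

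The problem is therefore to decide when two of the skew fields $D(V,\omega,L)$ are isomorphic.

There is one evident coincidence. If $u,w\in V_0$ and $\omega(u,w)=1$, the plane $\langle u,w\rangle$ splits off orthogonally and contributes a Weyl algebra $A_1$ as a tensor factor. Since $[wu,w]=w$, we have $A_1[w^{-1}]=A(K,0,\mathbb Z)$. So this plane can be replaced by the triple $(K,0,\mathbb Z)$ without changing the skew field.

Call a triple *reduced* if it is nondegenerate and $\omega(V_0,V_0)=0$. Finitely many such replacements turn any nondegenerate triple into a reduced one, called its *reduction*.

### Results

We show that there are no other coincidences.

**Theorem A.** *Let $(V,\omega,L)$ and $(V',\omega',L')$ be reduced triples over a field $K$ of characteristic $0$. Then $D(V,\omega,L)\cong D(V',\omega',L')$ as $K$-algebras if and only if the triples are isomorphic.*

**Corollary B.** *In the setting of McConnell's theorem:*

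1. *$\operatorname{Frac}(U(\mathfrak g)/\mathfrak p)$ and $\operatorname{Frac}(U(\mathfrak g')/\mathfrak p')$ are $k$-isomorphic if and only if their reduced triples become isomorphic under some $k$-isomorphism of the centres.*
2. *$\operatorname{Frac}(U(\mathfrak g)/\mathfrak p)$ is a Weyl field over its centre if and only if $\operatorname{rk}L=\dim\operatorname{rad}\omega$.*

The comparison of centres is a question of commutative birational geometry. It cannot be avoided, since abelian $\mathfrak g$ already gives every finitely generated extension of $k$. In the next family it is immediate.

**Corollary C.** *Let $\operatorname{char}k=0$. Let $\mathfrak g=\mathfrak t\ltimes k^m$, where the abelian Lie algebra $\mathfrak t$ acts diagonally, and let $L\subset\mathfrak t^*$ be the group generated by the weights. Within this family, a complete invariant of the $k$-algebra $D(\mathfrak g)$ is $\dim\mathfrak g$ together with the pair $(kL,L)$ up to linear isomorphism.*

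*In particular, define $\mathfrak g_\alpha$ by $[x,y]=y$, $[x,z]=\alpha z$, $[y,z]=0$. Then*
$$D(\mathfrak g_\alpha)\cong D(\mathfrak g_\beta)\iff \beta=\frac{a\alpha+b}{c\alpha+d}\ \text{ for some }\begin{pmatrix}a&b\\c&d\end{pmatrix}\in GL_2(\mathbb Z).$$

There is also a multiplicative analogue. Let $L$ be a lattice, that is, a free abelian group of finite rank, and let $q:L\times L\to k^\times$ be an alternating bicharacter. The *quantum torus* $k_q[L]$ has basis $x^a$ $(a\in L)$, with $x^ax^b\in k^\times x^{a+b}$ and $x^ax^b=q(a,b)x^bx^a$.

**Theorem D.** *Over any field $k$, two quantum tori have $k$-isomorphic skew fields of fractions if and only if they are isomorphic.*

### Previous results

McConnell [M2] studied isomorphisms of the *algebras* $A(V,\omega,L)$. The family $\mathfrak g_\alpha$ goes back to [GK, §8], and its skew fields were studied by Alev, Dumas and Lecoutre [ADL]. Sufficiency of the $GL_2(\mathbb Z)$ condition is classical. To my knowledge, necessity was known only for isomorphisms respecting the natural valuations, so the classification was open already in dimension three. Theorem A applies in all dimensions and imposes no condition on the isomorphism.

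Theorem D was known in one-parameter cases (Panov), for generic parameters (Artamonov), and for simple quantum tori (Richard [R1]); see the introduction of [R2]. Root-of-unity cases are due to Lorenz and to Reichstein–Youssin [RY]. Theorem D removes all hypotheses on the parameters and the field.

### Method

The starting point is the principle behind Yoshii's classification [Y, Lemmas 1.2 and 1.3]. The units of a quantum torus are monomials, so an isomorphism induces an isomorphism of lattices preserving the commutation data. Classification then becomes a problem about forms on lattices.

In a skew field every nonzero element is a unit, but taking leading terms still retracts the units onto the monomials (Lemma 1). Together with a lattice argument, this proves Theorem D.

For Theorem A we must first find a commutative subfield, common to both presentations, on which to use this retraction. We obtain it from a bimodule of minimal growth. Viewing an isomorphism as a holonomic bimodule is familiar for Weyl algebras [Ko]. Growth arguments for commuting fractional differential operators appear in [CHIY].

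## 2. Three lemmas

Let $T=k_q[L]$ be a quantum torus, possibly commutative, and let $\Delta=\operatorname{Frac}T$. Fix a total group order on $L$. The leading-term map $T\setminus\{0\}\to k^\times x^L$ is multiplicative, so it extends to a group homomorphism $\Delta^\times\to k^\times x^L$.

Let $\nu:\Delta^\times\to L$ be the exponent of the leading term. Using common denominators, one sees that $\nu(f+h)=\max(\nu f,\nu h)$ whenever $\nu f\ne\nu h$.

**Lemma 1.** *Let $T'=k_{q'}[L']\subset\Delta$ be a quantum torus with monomials $x'^a$ and with $\operatorname{Frac}T'=\Delta$. Then $g(a)=\nu(x'^a)$ defines a homomorphism $g:L'\to L$ with $q(ga,gb)=q'(a,b)$. If $g$ is injective, it is bijective.*

*Proof.* For the first statement, take leading terms in the relations of $T'$. If $g$ is injective, distinct monomials of $T'$ have distinct values of $\nu$. Hence $\nu(T'\setminus\{0\})\subset g(L')$, and so $L=\nu(\Delta^\times)\subset g(L')$. ∎

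A commutative version of this argument appears in [RY, §5].

The next lemma uses standard facts about finitely generated modules over enveloping algebras of finite-dimensional Lie algebras [KL, Ch. 7]:

- A good filtration has a Hilbert polynomial, whose degree is the GK dimension.
- The induced filtrations on submodules and quotients are good.
- Multiplicities are positive integers and are additive in the top dimension.

**Lemma 2.** *Let $A$ be a domain of GK dimension $n$ which is a quotient of $U(\mathfrak a)$, with $\dim\mathfrak a<\infty$. Let $\mathfrak b$ be a finite-dimensional solvable Lie subalgebra of $D=\operatorname{Frac}A$. Let $U=U(\mathfrak a)\otimes U(\mathfrak b)^{\rm op}$ act on $D$ by left and right multiplication. Then $D$ has a nonzero cyclic $U$-submodule of GK dimension $n$.*

*Proof.* We may assume $n\ge1$. Every nonzero submodule contains a copy of $A$, so has dimension at least $n$. We use induction on $\dim\mathfrak b$. For $\mathfrak b=0$, take $A$.

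Otherwise write $\mathfrak b=\mathfrak b_1\oplus Kt$ with $\mathfrak b_1$ an ideal. Let $U_1=U(\mathfrak a)\otimes U(\mathfrak b_1)^{\rm op}$, with standard filtration $U_1^{(j)}$. Among the finitely generated $U_1$-submodules of $D$ of dimension $n$, choose $M$ of least multiplicity. All its nonzero submodules have the same dimension and multiplicity. So we may take $M=U_1z$ cyclic, and every proper quotient of $M$ has dimension less than $n$.

Put $M_j=U_1^{(j)}z$ and $Q=\{y\in M:yt\in M\}$. Since $[\mathfrak b_1,t]\subset\mathfrak b_1$, for each $u\in U_1^{(j)}$ there is $u'\in U_1^{(j)}$ with
$$(uy)t=u(yt)+u'y\qquad(y\in D).\tag{1}$$
Thus $Q$ is a submodule. It is nonzero, because the Ore condition gives $0\neq a\in A$ with $aztz^{-1}\in A$, and then $az\in Q$.

The filtration $Q\cap M_j$ is good. Applying (1) to finitely many generators of this filtration gives a constant $c\geq 0$ with $(Q\cap M_j)t\subset M_{j+c}$ for all $j$.

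Write $M_j=W_j\oplus(Q\cap M_j)$. Then $\dim W_j=O(j^{n-1})$, and
$$M_jt^i\subset W_jt^i+M_{j+c}\,t^{i-1}\qquad(i\ge1).$$
Applying this repeatedly, starting from the highest power of $t$, gives
$$\sum_{i=0}^jM_jt^i\ \subset\ M_{j+cj}+\sum_{i=1}^jW_{j+c(j-i)}\,t^i .$$
The right side has dimension $O(j^n)$. By the Poincaré–Birkhoff–Witt theorem, the left side contains $U^{(j)}z$. So $Uz$ has dimension $n$. ∎

The last lemma is a standard consequence of Hodge theory.

**Lemma 3.** *Let $F$ be a finitely generated extension field of $\mathbb C$, and let $j\ge1$. Let $\Omega^j_{\log}\subset\Omega^j_F$ be the $\mathbb Q$-span of the forms $\operatorname{dlog}f_1\wedge\dots\wedge\operatorname{dlog}f_j$. Then the map*
$$\Omega^j_{\log}\otimes_{\mathbb Q}\mathbb C\to\Omega^j_F/d\Omega^{j-1}_F$$
*is injective.*

*Proof.* Suppose $\sum c_\ell\alpha_\ell=d\beta$, where $\alpha_\ell\in\Omega^j_{\log}$ and the $c_\ell\in\mathbb C$ are linearly independent over $\mathbb Q$. Choose a smooth affine model $X$ of $F$ on which $\beta$ is regular and all functions occurring in the $\alpha_\ell$ are units. The classes $[\alpha_\ell]$ lie in $(2\pi i)^jH^j(X,\mathbb Q)$, so they all vanish.

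Each $\alpha_\ell$ has logarithmic poles on a smooth compactification of $X$ with normal crossings boundary. Global logarithmic $j$-forms inject into $H^j(X,\mathbb C)$ by [De, 3.2.13–3.2.14]. Hence every $\alpha_\ell$ is zero. ∎

## 3. Reduced triples as data on a lattice

Let $(V,\omega,L)$ be reduced. Choose a complement $H$ of $V_0$ in $V$, and put $r=\dim H$ and $L_K=L\otimes_{\mathbb Z}K$. The natural map $L_K\to V^*$ has image $(V/V_0)^*=H^*$. Let $E_0$ be its kernel.

Since the triple is reduced, $u\mapsto\omega(\cdot,u)$ embeds $V_0$ in $H^*=L_K/E_0$. Write the image as $E/E_0$, where $E_0\subset E\subset L_K$. Put
$$N=\{(\lambda,u)\in L_K\oplus V_0:\ \lambda(v)+\omega(v,u)=0\text{ for all }v\in H\}.$$
Projection to $L_K$ maps $N$ isomorphically onto $E$. We have
$$s:=\dim N=n-2r,\qquad \operatorname{rk}L=\dim E_0+r.\tag{2}$$

Choose $\tilde\omega\in\Lambda^2L_K$ lifting $\omega|_H\in\Lambda^2H^*$, and let $\bar\omega$ be its image in $\Lambda^2(L_K/E)$. Primes denote the corresponding objects for a second reduced triple.

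**Lemma 4.** *If a group isomorphism $g:L'\to L$ carries $(E_0',E',\bar\omega')$ to $(E_0,E,\bar\omega)$, then the triples are isomorphic.*

*Proof.* The map $g$ identifies $H'$ with $H$ and $V_0'$ with $V_0$. These identifications respect the lattices and the pairings $H\times V_0\to K$. So $\omega$ and $\omega'$ differ only on $H\times H$, and their difference lies in the kernel of $\Lambda^2H^*\to\Lambda^2(H^*/V_0)$. It therefore has the form
$$\omega'(v,w)-\omega(v,w)=\omega(v,\psi w)+\omega(\psi v,w)$$
for a linear map $\psi:H\to V_0$. The map $v+u\mapsto v+\psi v+u$, for $v\in H$ and $u\in V_0$, pulls $\omega$ back to $\omega'$. Its transpose fixes $L$. ∎

## 4. Proof of Theorem A

Isomorphic triples clearly give isomorphic skew fields. For the converse, we construct $g$ as in Lemma 4.

The two triples, the isomorphism and its inverse are defined over a finitely generated subfield of $K$, which embeds in $\mathbb C$. The isomorphism extends after extending scalars and taking fractions. Reducedness and the data $(E_0,E,\bar\omega)$ commute with field extension, and whether a given $g$ matches these data does not depend on the field. So **we may assume $K=\mathbb C$**.

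Identify the two skew fields. Then $A=A(V,\omega,L)$ and $A'=A(V',\omega',L')$ are subalgebras of their common skew field of fractions $D$.

Let $C=\mathbb C[L]\otimes\operatorname{Sym}(V_0)\subset A$. This subalgebra is commutative because the triple is reduced. Let $\Phi=\operatorname{Frac}C$. The elements $v\in H$ act on $C$ by commuting derivations $\partial_v=\operatorname{ad}v$, with
$$\partial_vx^a=a(v)x^a,\qquad\partial_vu=\omega(v,u)\quad(u\in V_0).$$

### Step 1. A commutative field containing $\Phi$ and $\Phi'$

Let $a_i$ run through a basis of $L$. The span of $1$, $V$ and the $x^{\pm a_i}$ is a finite-dimensional solvable Lie algebra generating $A$. The same holds for $A'$.

By Lemma 2, some nonzero bimodule $AzA'$ has GK dimension $n$. It contains $zA'$, so $n'\le n$. By symmetry, $n=n'$.

The commutative noetherian ring $B=C\otimes C'$ acts on $D$ by $(c\otimes c')y=cyc'$. Replace $z$ by a nonzero element of $AzA'$ whose annihilator $P\subset B$ is prime. Then replace $A'$ by $zA'z^{-1}$. We may now assume that:

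- $M=AA'$ has GK dimension $n$;
- the annihilator $P$ of $1\in M$ in $B$ is prime.

Clearly $P\cap C=0=P\cap C'$. So the field $F=\operatorname{Frac}(B/P)$ contains both $\Phi$ and $\Phi'$. (It need not be a subfield of $D$.) Let $d=\operatorname{trdeg}_{\mathbb C}F$.

**Lemma 5.**

1. *Inside $F$, an element of $\Phi'$ algebraic over $\Phi$ lies in $\Phi$. The same holds with $\Phi$ and $\Phi'$ interchanged.*
2. *An element of $\Phi$ killed by all $\partial_v$ is constant.*

*Proof.* (1) Let $0\ne f\in\Phi'$ have minimal polynomial $\mu(T)=\sum c_iT^i$ over $\Phi$. The annihilator of $1\in D$ in $\Phi\otimes\Phi'$ is the localization of $P$, which is the kernel of $\Phi\otimes\Phi'\to F$. So $\sum c_if^i=0$ also holds in $D$.

Filter $A$ by degree in $H$. The associated graded ring is the commutative domain $C\otimes\operatorname{Sym}(H)$. Hence degree and principal symbol extend to $D^\times$, with symbols in a purely transcendental extension of $\Phi$.

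If $\deg f\neq0$, the nonzero terms $c_if^i$ have distinct degrees and cannot sum to zero. So $\deg f=0$, and the symbol of $f$ is a root of $\mu$. Since $\Phi$ is algebraically closed in a purely transcendental extension, $\mu$ is linear. The other statement follows in the same way from the filtration of $A'$.

(2) The $\partial_v$ act locally finitely on $C$, with joint generalized eigenspaces $x^a\operatorname{Sym}(V_0)$. By nondegeneracy they induce all constant-coefficient derivations of $\operatorname{Sym}(V_0)$. So their joint eigenvectors are the scalar multiples of the $x^a$.

Suppose all $\partial_v$ kill $f\in\Phi$. The nonzero ideal $\{c\in C:cf\in C\}$ is stable under them, so it contains some unit $x^a$. Thus $f\in C$, and hence $f\in\mathbb C$. ∎

### Step 2. A dimension count

Put $\mathbf H=H\oplus H'$. For $\xi=(v,v')\in\mathbf H$, define
$$\partial_\xi=\partial_v\otimes1+1\otimes\partial_{v'}\ \text{ on }B,\qquad \nabla_\xi y=vy-yv'\ \text{ on }M.$$
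With $\kappa=\omega|_H\oplus(-\omega'|_{H'})$, we have
$$\nabla_\xi(by)=(\partial_\xi b)y+b\nabla_\xi y,\qquad[\nabla_\xi,\nabla_\zeta]=\kappa(\xi,\zeta).\tag{3}$$

Let $O=B_P$, with maximal ideal $\mathfrak m$ and residue field $F$. These operators and identities extend to $O$ and $M_P$. Consider the $F$-linear map
$$F\otimes\mathbf H\to(\mathfrak m/\mathfrak m^2)^*,\qquad\xi\mapsto(p\mapsto\partial_\xi p\bmod\mathfrak m).$$
Let $\mathcal F$ be its kernel and $\tau$ its rank.

Write $\operatorname{dlog}$ for the linear extension of $a\mapsto dx^a/x^a$. The map $(\lambda,u)\mapsto\operatorname{dlog}\lambda+du$ identifies $C\otimes(L_{\mathbb C}\oplus V_0)$ with $\Omega^1_C$. In characteristic $0$, the map $F\otimes_C\Omega^1_C\to\Omega^1_F$ is injective. So we may regard $N$ and $N'$ as spaces of closed forms in $\Omega^1_F$, with $\dim_FFN=s$ and $\dim_FFN'=s'$.

The form $\operatorname{dlog}\lambda+du$ takes the value $\lambda(v)+\omega(v,u)$ on $\partial_v$. Hence $F\otimes\mathbf H$ is identified with the space of derivations $B\to F$ annihilating $N$ and $N'$. Derivations of $F$ are the derivations $B\to F$ that kill $P$. Therefore
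$$\mathcal F=\{\delta\in\operatorname{Der}_{\mathbb C}F:\ \delta\text{ annihilates }N\text{ and }N'\}.\tag{4}$$
Comparing dimensions and using (2), we get
$$d+\tau=r+r'+\dim_F(FN+FN')\ \ge\ r+r'+\frac{s+s'}2=n.\tag{5}$$

Let $S=\{y\in M_P:\mathfrak my=0\}$. This is an $F$-vector space, and it is nonzero because it contains the image of $1$.

**Lemma 6.** *We have $FN=FN'$, $r=r'$ and $\dim_FS<\infty$.*

*Proof.* The argument is a counting version of Kashiwara's lemma. Choose $\xi_1,\dots,\xi_\tau\in\mathbf H$ and $p_1,\dots,p_\tau\in\mathfrak m$ with $\partial_{\xi_i}p_j\equiv\delta_{ij}\pmod{\mathfrak m}$. Write $\nabla^I$, $\partial^I$ and $p^I$ for the corresponding ordered monomials.

Induction on $|I|$, using (3), gives
$$b\,\nabla^Iy=(-1)^{|I|}(\partial^Ib)\,y\qquad(y\in S,\ b\in\mathfrak m^{|I|}).$$
In particular, for $|J|\ge|I|$,
$$p^J\nabla^Iy=(-1)^{|I|}\,I!\,\delta_{IJ}\,y.\tag{6}$$

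Among the algebra generators of $B$ of filtration degree one, choose $w_1,\dots,w_d$ algebraically independent modulo $P$. Let $y_1,\dots,y_\rho\in S$ be $F$-linearly independent. After rescaling, we may assume they come from $M$.

We claim that the elements $w^\alpha\nabla^Iy_\ell$ are $\mathbb C$-linearly independent. Suppose $\sum b_{I,\ell}(w)\nabla^Iy_\ell=0$ is a nontrivial relation. Choose $J$ with $|J|$ maximal such that some $b_{J,\ell}\neq0$. Multiplying by $p^J$ and using (6) gives $\sum_\ell b_{J,\ell}(w)y_\ell=0$, a contradiction.

Hence, for some $j_0$, the term of degree $j+j_0$ in the standard filtration of $M$ has dimension at least
$$\rho\binom{j+d+\tau}{d+\tau}.$$
Thus $d+\tau\le n$, and equality holds in (5). This forces $FN=FN'$, so $s=s'$ and $r=r'$. The same estimate now bounds $\rho$ by the multiplicity of $M$. ∎

### Step 3. Recovering $E_0$ and $E$

Let $\eta_1,\dots,\eta_s$ be a basis of $N$. Given $\eta'\in N'$, write $\eta'=\sum f_i\eta_i$ with $f_i\in F$. All these forms are closed, so $\sum df_i\wedge\eta_i=0$. Contracting shows that every derivation of $F$ annihilating $N$ kills each $f_i$.

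Apply this first to the derivations of $F$ over $\Phi$. It follows that $f_i$ is algebraic over $\Phi$. Apply it next to extensions of the $\partial_v$ to $F$. It follows that the coefficients of the monic minimal polynomial of $f_i$ are killed by all $\partial_v$. By Lemma 5(2) they are constant, so $f_i\in\mathbb C$. Therefore
$$N=N'\quad\text{in }\Omega^1_F .$$

Put $\Gamma=F^\times/\mathbb C^\times$, and regard $L$ and $L'$ as subgroups of $\Gamma$ via their monomials. The map $\operatorname{dlog}$ identifies $\Gamma_{\mathbb Q}$ with $\Omega^1_{\log}$. By Lemma 3, $\Gamma_{\mathbb C}$ embeds in $\Omega^1_F/dF$.

Under this embedding, $E$ is the image of $N$. Also $E_0=\{\lambda\in\Gamma_{\mathbb C}:\operatorname{dlog}\lambda\in N\}$. Hence
$$E=E',\qquad E_0=E_0'\qquad\text{in }\Gamma_{\mathbb C}.\tag{7}$$

Write $\eta_i=\operatorname{dlog}e_i+du_i$, so that $e_1,\dots,e_s$ is a basis of $E$. Define
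$$\Theta=\tilde\omega\wedge e_1\wedge\dots\wedge e_s\in\Lambda^{s+2}L_{\mathbb C},\qquad
\Theta'=\tilde\omega'\wedge e_1\wedge\dots\wedge e_s\in\Lambda^{s+2}L'_{\mathbb C}.$$
Extend $\operatorname{dlog}$ to an algebra map $\Lambda\Gamma_{\mathbb C}\to\Omega^\bullet_F$.

### Step 4. Comparing the alternating forms

**Lemma 7.** *The form $\operatorname{dlog}\Theta-\operatorname{dlog}\Theta'$ is exact.*

*Proof.* Extend $\partial_\xi$, $\nabla_\xi$ and $\kappa$ by $O$-linearity to $O\otimes\mathbf H$. This is a Lie algebra of derivations of $O$, and (3) gives
$$[\nabla_\xi,\nabla_\zeta]=\nabla_{[\xi,\zeta]}+\kappa(\xi,\zeta).\tag{8}$$
The subalgebra $\mathcal G=\{\xi:\partial_\xi\mathfrak m\subset\mathfrak m\}$ maps onto $\mathcal F$, with kernel $\mathfrak m\otimes\mathbf H$.

For $\xi\in\mathcal G$, the operator $\nabla_\xi$ preserves $S$, and $\partial_\xi$ acts on $\mathfrak m/\mathfrak m^2$. Both satisfy the Leibniz rule over $F$. Fix $F$-bases of these two finite-dimensional spaces, and let $X(\xi)$ and $Y(\xi)$ be the matrices giving the images of the basis vectors. Define the $O$-linear map
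$$\theta:\mathcal G\to F,\qquad\theta(\xi)=\frac{\operatorname{tr}X(\xi)}{\dim_FS}+\operatorname{tr}Y(\xi).$$

Let $p\in\mathfrak m$ and $\xi\in\mathbf H$. Then $\nabla_{p\xi}$ acts on $S$ as the scalar $-\partial_\xi p$. The operator $\partial_{p\xi}$ acts on $\mathfrak m/\mathfrak m^2$ by $h\mapsto(\partial_\xi h)p$, which has trace $\partial_\xi p$. So $\theta(p\xi)=0$, and $\theta$ descends to an $F$-linear form on $\mathcal F$. Extend it to an element $\theta\in\Omega^1_F$.

In matrices, (8) reads
$$\partial_\xi X(\zeta)-\partial_\zeta X(\xi)+[X(\xi),X(\zeta)]=X([\xi,\zeta])+\kappa(\xi,\zeta)\,\mathrm{Id}.$$
The matrices $Y$ satisfy the same identity without the last term. Taking traces gives $d\theta=\kappa$ on $\mathcal F$.

By the choice of $\tilde\omega$ and $\tilde\omega'$, the form $\operatorname{dlog}\tilde\omega-\operatorname{dlog}\tilde\omega'$ also restricts to $\kappa$ on $\mathcal F$. By (4) and Step 3, $\mathcal F$ is the annihilator of $N$. Therefore
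$$(\operatorname{dlog}\tilde\omega-\operatorname{dlog}\tilde\omega'-d\theta)\wedge\eta_1\wedge\dots\wedge\eta_s=0.$$
The wedge of an exact form with a closed form is exact, and each $\eta_i-\operatorname{dlog}e_i$ is exact. The lemma follows. ∎

Any $\mathbb Q$-linear map $\varphi:\mathbb C\to\mathbb Q$ acts on the coefficients of $\Lambda\Gamma_{\mathbb C}=(\Lambda\Gamma_{\mathbb Q})\otimes_{\mathbb Q}\mathbb C$. Lemmas 3 and 7 give
$$\operatorname{dlog}\Theta=\operatorname{dlog}\Theta',\qquad\operatorname{dlog}\varphi(\Theta)=\operatorname{dlog}\varphi(\Theta')\ \text{ for all }\varphi.\tag{9}$$

### Step 5. A common subfield

The *support* of a multivector in $\Lambda^jW$ is the smallest subspace $W_1$ such that the multivector lies in $\Lambda^jW_1$. It is the image of the contraction map $\Lambda^{j-1}W^*\to W$. So it is compatible with field extensions and with injective linear maps.

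Let $L_1$ be the intersection of $L$ with the sum of the supports in $L_{\mathbb Q}$ of all $\varphi(e_i)$ and all $\varphi(\Theta)$. Then $L_1$ is the smallest direct summand of $L$ such that
$$E\subset(L_1)_{\mathbb C},\qquad\Theta\in\Lambda^{s+2}(L_1)_{\mathbb C}.\tag{10}$$
Define $L_1'\subset L'$ in the same way from $\Theta'$.

The map $F\otimes L\to\Omega_F^1$ is injective. So $F\cdot\operatorname{dlog}L_1$ is the sum of the supports of the forms $\operatorname{dlog}\varphi(e_i)$ and $\operatorname{dlog}\varphi(\Theta)$. By (9),
$$F\cdot\operatorname{dlog}L_1=F\cdot\operatorname{dlog}L_1'.$$

Thus $\operatorname{rk}L_1=\operatorname{rk}L_1'$. Moreover, the subfields $\mathbb C(L_1)$ and $\mathbb C(L_1')$ generated by the corresponding monomials have the same algebraic closure in $F$.

By Lemma 5(1), $\mathbb C(L_1')\subset\Phi$. Since $L_1$ is a direct summand of $L$, the field $\Phi$ is purely transcendental over $\mathbb C(L_1)$. Hence $\mathbb C(L_1')\subset\mathbb C(L_1)$. By symmetry,
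$$F_1:=\mathbb C(L_1)=\mathbb C(L_1').$$

### Step 6. The lattice isomorphism

Apply Lemma 1 to the commutative tori $\mathbb C[L_1]$ and $\mathbb C[L_1']$ in $F_1$. We obtain a homomorphism $\nu:F_1^\times/\mathbb C^\times\to L_1$ and its restriction $g:L_1'\to L_1$.

The map $\nu$ is the identity on $L_1$, and $E=E'$ lies in both $(L_1)_{\mathbb C}$ and $(L_1')_{\mathbb C}$. So the complexification of $g$ fixes $E$ pointwise.

We claim that $g\Theta'=\Theta$. Use $\operatorname{dlog}$ to identify $\Omega^\bullet_{F_1}$ with $F_1\otimes\Lambda L_1$. Let $O_\nu$ be the valuation ring of $\nu$, whose residue field is $\mathbb C$. For a nonzero Laurent polynomial $f=\sum c_ax^a$, the form
$$\operatorname{dlog}f=\sum_a\frac{c_ax^a}{f}\otimes a$$
has coefficients in $O_\nu$, and it reduces to $\nu(f)$ modulo the maximal ideal. By additivity, the same holds for every $f\in F_1^\times$.

Hence $\operatorname{dlog}\Theta$ reduces to $\Theta$, and $\operatorname{dlog}\Theta'$ reduces to $g\Theta'$. These two forms are equal, by (9) and the injectivity of $\Omega^\bullet_{F_1}\to\Omega^\bullet_F$. This proves the claim.

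So the subgroup $g(L_1')$ also satisfies (10). By minimality of $L_1$, it has full rank in $L_1$. Since $\operatorname{rk}L_1'=\operatorname{rk}L_1$, the map $g$ is injective. By Lemma 1, it is bijective.

By (2), (7) and Lemma 6, $\operatorname{rk}L=\operatorname{rk}L'$. Since $L_1$ and $L_1'$ are direct summands, $g$ extends to an isomorphism $L'\to L$. It carries $E_0'$ to $E_0$ and $E'$ to $E$.

Finally, $g\Theta'=\Theta$ says that
$$(g\tilde\omega'-\tilde\omega)\wedge e_1\wedge\dots\wedge e_s=0,$$
which is equivalent to $g\bar\omega'=\bar\omega$. Lemma 4 completes the proof of Theorem A. ∎

## 5. Proofs of the corollaries

**Proof of Corollary B.** An isomorphism of skew fields restricts to an isomorphism of their centres. After identifying the centres, (1) is Theorem A.

For (2), note that $\operatorname{rk}L-\dim\operatorname{rad}\omega$ is unchanged by reduction, since each step adds $1$ to both terms. The $m$-th Weyl field has reduced triple $(K^m,0,\mathbb Z^m)$, for which this number is $0$. Theorem A gives necessity.

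Conversely, every reduced triple satisfies
$$\dim\operatorname{rad}\omega\le\dim V/V_0\le\operatorname{rk}L.$$
If the outer terms are equal, then $V=V_0\oplus\operatorname{rad}\omega$. As $V_0$ is isotropic, $\omega=0$, and then $V_0=0$ by nondegeneracy. So $L$ is generated by a basis of $V^*$, and the triple is $(K^m,0,\mathbb Z^m)$. ∎

**Proof of Corollary C.** Split the weight map $\mathbb Z^m\to L$, and split off from $\mathfrak t$ the common kernel of the weights. This presents $D(\mathfrak g)$ as $D(V,0,L)$ over a purely transcendental extension $K$ of $k$, where
$$V^*=kL\otimes_kK,\qquad\operatorname{trdeg}_kK=\dim\mathfrak g-\operatorname{rk}L-\dim kL.$$
This triple is reduced.

An isomorphism of two such triples amounts to an isomorphism of the lattices that matches the kernels of the maps $L_K\to V^*$. These kernels are defined over $k$. So the condition does not depend on the chosen $k$-isomorphism of centres, and it says exactly that $(kL,L)\cong(kL',L')$. The first assertion now follows from Theorem A and the formula for $\operatorname{trdeg}_kK$.

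For $\mathfrak g_\alpha$, the pair is $(k,\mathbb Z+\mathbb Z\alpha)$. The groups $\mathbb Z+\mathbb Z\alpha$ and $\mathbb Z+\mathbb Z\beta$ are proportional exactly when $\alpha$ and $\beta$ are $GL_2(\mathbb Z)$-equivalent. ∎

**Example.** The form $\omega$ also contributes moduli. For $c\in K$, let $D_c$ be the skew field with generators $v_1,v_2,x_1,x_2$ and relations
$$[v_i,x_j]=\delta_{ij}x_j,\qquad[x_1,x_2]=0,\qquad[v_1,v_2]=c.$$
By Theorem A, $D_c\cong D_{c'}$ over $K$ if and only if $c'=\pm c$. Only $D_0$ is a Weyl field.

## 6. Proof of Theorem D

Suppose $T=k_q[L]$ and $T'=k_{q'}[L']$ have the same skew field of fractions. It suffices to find an isomorphism $L'\to L$ carrying $q'$ to $q$. Lemma 1 gives form-preserving homomorphisms $g:L'\to L$ and $g':L\to L'$. Let $n=\operatorname{rk}L$.

*The ranks agree.* The set $\nu(T'\setminus\{0\})$ generates $L$. So there are $f_1,\dots,f_n\in T'$ whose values $\nu(f_i)$ are linearly independent. The ordered monomials in the $f_i$ have distinct values, so they are linearly independent over $k$. Hence $\operatorname{rk}L'=\operatorname{GKdim}T'\ge n$. By symmetry, equality holds.

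*The map $g$ is onto modulo the radical $R$ of $q$.* Let $G\subset k^\times$ be the finitely generated group generated by the values of $q$. Define
$$j:L\to\operatorname{Hom}(L,G),\qquad j(a)=q(a,\cdot),$$
so that $\ker j=R$. Put $J=j(L)$ and $c=gg'$, and let $c^*$ denote precomposition with $c$. Since $c$ preserves $q$, we have $c^*jc=j$. Therefore
$$J\subset c^*J\subset(c^*)^2J\subset\cdots.$$

The group $\operatorname{Hom}(L,G)$ is finitely generated, so this chain stabilizes at some $J_\infty=(c^*)^mJ$. On $J_\infty$ the map $c^*$ is surjective, hence bijective. Since $(c^*)^m$ maps both $J$ and $J_\infty$ onto $J_\infty$, we get $J=J_\infty$.

Now $c^*(jcL)=J=c^*J$, so $jcL=J$. Thus $c(L)+R=L$, and in particular
$$g(L')+R=L.$$

*Case 1: $R\subset pL$ for some prime $p$.* Then $g$ is surjective modulo $p$, so $\det g\ne0$. By Lemma 1, $g$ is an isomorphism.

*Case 2: there is no such prime.* Then $L/(R+pL)$ has dimension less than $n$ over $\mathbb F_p$ for every $p$. Hence the finitely generated group $\Lambda^n(L/R)$ is zero.

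Two generating $n$-tuples of an abelian group are $GL_n(\mathbb Z)$-equivalent if and only if their wedge products agree up to sign [RY, §2]. Apply this to the images in $L/R$ of a basis of $L$ and, under $g$, of a basis of $L'$. We obtain an isomorphism $h:L'\to L$ with $h\equiv g\pmod R$. Then
$$q(ha,hb)=q(ga,gb)=q'(a,b),$$
as required. ∎
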